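# How many exponentials does a product formula need?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a product formula approximating $e^{it(A+B)}$ to error $\varepsilon$ needs $\Omega\big(t\log(1/\varepsilon)/\log\log(1/\varepsilon)\big)$ exponentials. We also construct formulas with $(t+\ell)\,\ell\,(\log\ell)^{O(1)}$ exponentials, where $\ell=\log(t/\varepsilon)$. For $e^{-t}\le\varepsilon\le1/t$ the optimal cost is therefore $t\ell^{1+o(1)}$; the best previous upper bound was $t\ell^{4/3+o(1)}$. We further solve the classical order conditions of order $p$ exactly, in closed form, with at most $p^6$ exponentials, and show that more than $p^2/4$ are necessary. The lower bounds come from the Baker–Campbell–Hausdorff formula in the case where all commutators commute, which Kurlin used to describe compressed Drinfeld associators.

## 1. Introduction

Products are written from left to right in increasing index. Fix $J\ge2$. A *product formula* of length $m$ is an expression
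$$W=\prod_{j=1}^m e^{ic_jH_{a_j}},\qquad c_j\in\mathbb R,\quad a_j\in\{1,\dots,J\}.$$
It has *error $\varepsilon$ at time $t$* if
$$\|W-e^{it(H_1+\dots+H_J)}\|\le\varepsilon$$
for all Hermitian matrices $H_a$, of any size, with $\|H_a\|\le1$. Let $M(t,\varepsilon)$ be the least length of such a formula. The coefficients may depend on $t$ and $\varepsilon$ in any way and may be arbitrarily large. We call the formula *confined* if, for each $a$, all partial sums of the coefficients of $H_a$ lie in $[-2t,2t]$.

The classical measure of accuracy is the order. For noncommuting indeterminates $A,B$, a formula has *order $p$* if
$$\prod_{j=1}^m e^{c_j\tau X_j}=e^{\tau(A+B)}+O(\tau^{p+1}),\qquad X_j\in\{A,B\},\tag{1}$$
with $c_j$ independent of $\tau$. Let $m(p)$ be the least length of such a formula with real coefficients.

### Previous results

**Upper bounds on $M$.** Berry, Ahokas, Cleve and Sanders [1] obtained $M\le t\,e^{O(\sqrt\ell)}$ from Suzuki's formulas, where $\ell=\log(t/\varepsilon)$. Murota, Dai and Koczor [10] recently proved the first bound with polylogarithmic overhead:
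$$M(t,\varepsilon)=O\big((t\ell^{4/3}+\ell^2)\log^2\ell\big).$$

**Lower bounds.** The standard lower bounds for Hamiltonian simulation are $\Omega(t)$ [1] and $\Omega(\log(1/\varepsilon)/\log\log(1/\varepsilon))$ [2]. For general quantum algorithms they cannot be multiplied, because quantum signal processing, which uses ancillas, needs only $O(t+\log(1/\varepsilon))$ queries [8]. There are also lower bounds on the error of particular formulas [5]. I know of no earlier bound that excludes cost $O(t+\log(1/\varepsilon))$ for arbitrary product formulas.

**Order.** The recursion of Creutz–Gocksch, Suzuki and Yoshida [4, 11, 14] gives $m(p)\le2\cdot3^{p/2-1}+1$ for even $p$. Shorter formulas have been found numerically at low orders [3, 9]. The number of order conditions is exponential in $p$, and so is the length of every earlier exact construction known to me. The cancellation in [10] takes place in an auxiliary step size and holds up to a small remainder, so it gives an error bound rather than an identity (1). I know of no earlier superlinear lower bound on $m(p)$.

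### New results

**Theorem 1.** There are constants $c,C,\varepsilon_0>0$, depending only on $J$, such that the following hold for all $t\ge1$ and $0<\varepsilon\le\varepsilon_0$. Put $\ell=\log(t/\varepsilon)$ and $\ell_0=\log(1/\varepsilon)$.

- **(a)** $M(t,\varepsilon)\ge c\,t\,\ell_0/\log\ell_0$.
- **(b)** $M(t,\varepsilon)\le C(t+\ell)\,\ell\log^{14}\ell$, and a confined formula achieves this bound.
- **(c)** Every confined formula with error $\varepsilon$ at time $t$ has length at least $c\,\ell_0^2/\log^4\ell_0$.

For $e^{-t}\le\varepsilon\le1/t$, parts (a) and (b) give $M=t\ell$ up to powers of $\log\ell$. For confined formulas, the optimal length is $(t+\ell)\ell$ up to such powers whenever $\varepsilon\le\min(1/t,\varepsilon_0)$. At $t=\log(1/\varepsilon)$, part (a) separates product formulas almost quadratically from quantum signal processing.

**Theorem 2.** For every $p\ge2$,
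$$\left\lfloor\frac{(p+1)^2}{4}\right\rfloor+1\le m(p)\le p^6.$$
The lower bound also holds for complex coefficients.

The lower bound is attained for $p=2$ and $p=4$ by the classical formulas of lengths 3 and 7. The coefficients for the upper bound are given explicitly in (6).

### Sources of the ideas

Kurlin [7] observed that when all commutators commute, the Baker–Campbell–Hausdorff (BCH) series becomes an explicit function of two commuting variables. An equation between products of exponentials then becomes a linear functional equation. We apply this compression to product formulas. It turns a formula into a quadrature rule in the plane, which we test against polynomials vanishing at its nodes, as in classical lower bounds for cubature.

Both upper bounds use the polygon identity of [10], restated as Lemma 5. For Theorem 2, the new ingredient is an exact polynomial family to which that identity applies (Lemma 7). Its Chebyshev-spaced steps are suggested by Uhrig's decoupling sequence [13]. Theorem 1(b) follows the auxiliary-clock design of [10], with our high-order formula in place of the second-order step.

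## 2. The compressed equation and the lower bound in Theorem 2

A formula in two generators $A,B$ determines a path $\Gamma$ with vertices $v_0=(0,0),v_1,\dots,v_m$. Here $v_j-v_{j-1}$ is $(c_j,0)$ if the $j$th generator is $A$, and $(0,c_j)$ if it is $B$. For a function $f(x,y)$, put
$$\Lambda(f)=\Lambda_{\Gamma,t}(f)=\sum_{j:\,X_j=A}\big(f(v_j)-f(v_{j-1})\big)-\int_0^t\partial_xf(s,s)\,ds.\tag{2}$$

Consider the matrices
$$A=\begin{pmatrix}\lambda&\lambda\\0&0\end{pmatrix},\qquad B=\begin{pmatrix}\mu&0\\0&0\end{pmatrix}.$$
All commutators in the Lie algebra they generate commute. Direct multiplication gives
$$\Big(\prod_je^{c_jX_j}-e^{t(A+B)}\Big)_{12}=\Lambda(e^{\lambda x+\mu y}).\tag{3}$$

This is the compressed BCH formula. Indeed, suppose that $t=1$ and $v_m=(1,1)$. Write the logarithm of the product, modulo commutators of commutators, as $A+B+g(\operatorname{ad}A,\operatorname{ad}B)[A,B]$. Then (3) says
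$$g(\lambda,\mu)=-\frac{\lambda+\mu}{\lambda\mu\,(e^{\lambda+\mu}-1)}\,\Lambda(e^{\lambda x+\mu y}).$$
For $e^Ae^B$ this is [7, Propositions 2.8 and 2.12].

**Proof of the lower bound in Theorem 2.** Suppose that (1) holds with complex $c_j$, and take $t=1$. The terms of degree one give $v_m=(1,1)$. Expanding (3) in $\lambda,\mu$ shows that $\Lambda$ annihilates every polynomial of degree at most $p$.

Let $Z\subset\mathbb C^2$ be the set of vertices with $x\ne y$, so that $|Z|\le m-1$. Taking $f=(x-y)u$ in (2) gives
$$u|_Z=0,\ \ \deg u\le p-1\quad\Longrightarrow\quad\int_0^1u(s,s)\,ds=0.\tag{4}$$

Let $V_k$ be the space of functions on $Z$ given by polynomials of degree at most $k$, with $V_{-1}=0$. For $0\le k\le p-1$, put $e=\min(k,p-1-k)$. We claim that the map
$$V_{k-1}\oplus\mathbb C[y]_{\le e}\to V_k,\qquad(u,\phi)\mapsto(x-y)u+\phi(y)$$
is injective.

Suppose that $(x-y)u+\phi(y)$ vanishes on $Z$. Multiply it by $\bar\phi(y)$, the polynomial with conjugate coefficients. The product has degree at most $k+e\le p-1$, so (4) gives $\int_0^1|\phi|^2=0$. Thus $\phi=0$. Then $u|_Z=0$, since $x\ne y$ on $Z$. This proves the claim, and hence
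$$m-1\ge\dim V_{p-1}\ge\sum_{k=0}^{p-1}\min(k+1,p-k)=\left\lfloor\frac{(p+1)^2}4\right\rfloor.\qquad\square$$

## 3. The lower bounds in Theorem 1

Setting the other generators to zero, we may assume that $J=2$. We write $A,B$ for the generators and assume $m\ge1$. The matrices in (3) are not Hermitian, so we first recover $\Lambda$ as a derivative along a family of Hermitian pairs.

Call $f$ *admissible* if $f=g\circ L$, where:

- $g(\xi)=\sum_{\omega\in\Omega}\hat g(\omega)e^{i\omega\cdot\xi}$ is real-valued, and $\Omega=\mathbb Z^2\cap([-n_1,n_1]\times[-n_2,n_2])$ for integers $n_1,n_2\ge0$;
- $L:\mathbb R^2\to\mathbb R^2$ is linear, and the numbers defined by $\omega\cdot L(x,y)=\lambda_\omega x+\mu_\omega y$ satisfy $|\lambda_\omega|,|\mu_\omega|\le1/2$ for $\omega\in\Omega$.

**Lemma 3.** If the formula has error $\varepsilon\in(0,1]$ at time $t$, then every admissible $f$ satisfies
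$$|\Lambda(f)|\le10(m+t)\sqrt\varepsilon\,\|g\|_\infty.$$

*Proof.* Normalize $\|g\|_\infty=1$. Let $\Omega'$ be the integer box with $n_1,n_2$ doubled. On $\mathbb C^{\Omega'}$ define
$$A=\operatorname{diag}(\lambda_\omega),\qquad B=\operatorname{diag}(\mu_\omega),\qquad Y_{\omega\omega'}=\hat g(\omega-\omega').$$
These matrices are Hermitian of norm at most 1. For $Y$, this holds because it is a compression of multiplication by $g$. Put
$$Y(x,y)=e^{i(xA+yB)}Ye^{-i(xA+yB)}.$$
Since $\Omega+\Omega\subset\Omega'$, the indicator vectors of the two boxes satisfy
$$\langle\mathbf 1_{\Omega'},Y(x,y)\mathbf 1_\Omega\rangle=|\Omega|\,f(x,y).$$
As $|\Omega'|\le4|\Omega|$, it follows that $|\Lambda(f)|\le2\|\Lambda(Y(\cdot))\|$, where $\Lambda$ acts entrywise.

Let $A_\phi=e^{-i\phi Y}Ae^{i\phi Y}$ for real $\phi$. Let $W(\phi)$ be the formula evaluated at $(A_\phi,B)$, and put $U(\phi)=e^{it(A_\phi+B)}$ and $E=W-U$. By hypothesis, $\|E(\phi)\|\le\varepsilon$.

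We have $e^{icA_\phi}=e^{-i\phi Y}e^{icA}e^{i\phi Y}$. Hence $\|W''\|\le4m^2$, whatever the coefficients are. Duhamel's formula, with $\|A_\phi'\|\le2$ and $\|A_\phi''\|\le4$, gives $\|U''\|\le4t^2+4t$. Thus $\|E''\|\le4(m+t)^2$. A central difference with step $h=\sqrt\varepsilon/(m+t)$ yields
$$\|E'(0)\|\le\varepsilon/h+2h(m+t)^2=3(m+t)\sqrt\varepsilon.$$

The product rule and Duhamel's formula also give $W'(0)=iI_1W(0)$ and $U'(0)=iI_0U(0)$, where
$$I_1=\sum_{j:\,X_j=A}\big(Y(v_j)-Y(v_{j-1})\big),\qquad I_0=\int_0^t\partial_xY(s,s)\,ds.$$
Therefore
$$E'(0)=i\Lambda(Y(\cdot))W(0)+iI_0E(0).$$
Since $W(0)$ is unitary and $\|I_0\|\le2t$, we obtain
$$\|\Lambda(Y(\cdot))\|\le3(m+t)\sqrt\varepsilon+2t\varepsilon\le5(m+t)\sqrt\varepsilon.\qquad\square$$

The next lemma constructs a test function whose effectiveness depends only on the number $m/t$ of exponentials per unit time.

**Lemma 4.** Let $\Gamma$ be any real path as above with $m\ge1$ steps, and let $t\ge1$. There are an integer $1\le k\le1+202m/t$ and a nonzero admissible $f$ with $|\Omega|\le6kt$ such that
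$$|\Lambda_{\Gamma,t}(f)|\ge\tfrac12(256k^3)^{-k}(m+t)\|g\|_\infty.$$

*Proof.* Put
$$n=\left\lfloor\frac t{16\pi}\right\rfloor,\qquad d=2n+1,\qquad k=\left\lceil\frac{2(m+1)}d\right\rceil.$$
Then $t/(16\pi)<d\le t$. Hence $k\le1+202m/t$ and $m\le kt/2$. Define
$$w(x,y)=256k^3\sin\frac{x-y}{4k}.$$

Let $V$ be the space of tuples $(C_0,\dots,C_{k-1})$ of real trigonometric polynomials, of period $t$ and degree at most $n$, such that
$$\sum_{j=0}^{k-1}w(x,y)^jC_j(y)=0\quad\text{at every vertex of }\Gamma.\tag{5}$$
Then $\dim V\ge kd-(m+1)\ge kd/2$.

Take $4d$ equally spaced points $y_a$ in one period. The inequalities $|C_j(y_a)|\le1$ define a compact polytope in $V$. Choose an extreme point of this polytope. At least $\dim V$ of the inequalities are equalities there. So for some index $r$ we have $|C_r(y_a)|=1$ for at least $d/2$ values of $a$. Since $C_r^2$ has degree less than $4d$,
$$\frac1t\int_0^tC_r^2=\frac1{4d}\sum_aC_r(y_a)^2\ge\frac18.$$
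Every point is within $t/(8d)$ of the periodic grid. Bernstein's inequality therefore gives $\|C_j\|_\infty\le1+\frac\pi8\|C_j\|_\infty$, so $\|C_j\|_\infty\le2$ for all $j$.

Set
$$f(x,y)=C_r(y)\sum_{j=r}^{k-1}w(x,y)^{j-r+1}C_j(y).$$
This is a trigonometric polynomial $g$ of degree at most $k$ in $(x-y)/(4k)$ and at most $2n$ in $2\pi y/t$. It is admissible, because $|\lambda_\omega|\le1/4$ and $|\mu_\omega|\le1/4+4\pi n/t\le1/2$. Also
$$|\Omega|=(2k+1)(4n+1)\le6kt,\qquad\|g\|_\infty\le4k(256k^3)^k.$$

At a vertex with $|w|\le1$, the definition gives $|f|\le4k$. At a vertex with $|w|>1$, equation (5) gives
$$f=-C_r\sum_{j<r}w^{j-r+1}C_j.$$
All exponents here are nonpositive, so again $|f|\le4k$. The sum in (2) thus has modulus at most $8km\le4k^2t$.

On the diagonal, $w=0$ and $\partial_xw=64k^2$. The integral in (2) therefore equals $64k^2\int_0^tC_r^2\ge8k^2t$. Consequently
$$|\Lambda(f)|\ge4k^2t\ge2k(m+t).$$
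Together with the bound on $\|g\|_\infty$, this proves the lemma. $\square$

**Proof of Theorem 1(a).** Lemmas 3 and 4 give
$$\varepsilon\ge\frac1{400}(256k^3)^{-2k}\quad\text{for some }1\le k\le1+202m/t.$$
Hence $\ell_0=O(k\log2k)$, so $k=\Omega(\ell_0/\log\ell_0)$. For small $\varepsilon_0$ this forces $k\ge2$, and then $m\ge kt/404$. $\square$

**Proof of Theorem 1(c).** Substituting $A/t,B/t$ for $A,B$ reduces to the case $t=1$, with all vertices in $[-2,2]^2$. By (a), we may assume that $m$ is large.

Apply Lemma 4 to the dilated path $\sqrt m\,\Gamma$ and the time $\sqrt m$. Then $k=O(\sqrt m)$, and $f$ is a sum of $O(m)$ exponentials whose coefficients have modulus at most $\|g\|_\infty$. Note that $\Lambda_{a\Gamma,a}(f)=\Lambda_{\Gamma,1}(f(a\,\cdot))$ for $a>0$. So for some $\lambda,\mu\in[-\frac12,\frac12]$, the entire function
$$\psi(z)=\Lambda_{\Gamma,1}\big(e^{iz(\lambda x+\mu y)}\big)$$
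satisfies $|\psi(\sqrt m)|\ge e^{-O(\sqrt m\log m)}$.

Confinement gives $|\psi(z)|\le(2m+|z|)e^{2|z|}$ for all complex $z$. Lemma 3, applied to a cosine and a sine, gives
$$|\psi(z)|\le\eta:=20(m+1)\sqrt\varepsilon\qquad(-1\le z\le1).$$
If $\eta\ge1$, the claim is immediate. Otherwise, apply Hadamard's three-circles theorem to $\psi((\zeta+\zeta^{-1})/2)$ on the annulus $1\le|\zeta|\le4\sqrt m$. The point $z=\sqrt m$ corresponds to some $\zeta\in[1,2\sqrt m]$, so
$$|\psi(\sqrt m)|\le\eta^{\log2/\log(4\sqrt m)}\,e^{O(\sqrt m)}.$$
Comparing the two bounds on $|\psi(\sqrt m)|$ gives $\ell_0=O(\sqrt m\log^2m)$, which proves (c). $\square$

## 4. Exact order with polynomial length

The following identity and its proof are due to Murota, Dai and Koczor [10].

**Lemma 5 (polygon identity).** Let $F(z)$ be a formal power series over a real associative unital algebra, with $F(0)$ invertible. For $N\ge2$,
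$$\prod_{k=1}^{2N-1}F\Big(z\sin^2\frac{k\pi}{2N}\Big)^{(-1)^{k-1}}=F(0)+O(z^N).$$

*Proof.* Replacing $F$ by $F\,F(0)^{-1}$, we may assume that $F(0)=1$. Consider
$$\prod_{k=0}^{2N-1}F\Big(z\,\frac{1-\cos(\theta+k\pi/N)}2\Big)^{(-1)^{k-1}}.$$
When $\theta$ is an odd multiple of $\pi/(2N)$, a cyclic rotation of this word has the form $uu^{-1}$, so the product is 1. For $1\le n<N$, the coefficient of $z^n$ is thus a trigonometric polynomial in $\theta$ of degree at most $n$ with $2N$ zeros in a period. It vanishes identically. Now set $\theta=0$. $\square$

Fix $p\ge2$. Let $b$ be the least even integer with $b\ge p(p-1)/2$, and put
$$\rho(\beta)=(\cos\beta)^{\,b-p(p-1)/2}\prod_{n=2}^p\frac{\sin n\beta}{n\sin\beta}.$$
This is an even, $\pi$-periodic trigonometric polynomial of degree $b$, with $\rho(0)=1$ and $|\rho|\le1$. For $1\le n\le p$, the trigonometric polynomial $\rho(\beta)\sin\beta$ is divisible by $\sin n\beta$.

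Let $N$ be the least power of two exceeding $p(b+1)/2$. For $1\le k\le2N-1$, put $\beta_k=k\pi/(2N)$ and $n_k=N/\gcd(k,N)$, and define
$$\gamma_{kj}=(-1)^{k-1}\rho(\beta_k)\,\sin\beta_k\,\sin\big((2j-1)\beta_k\big),\qquad1\le j\le n_k.\tag{6}$$

**Theorem 6.** Let $S(\tau)=1+\tau X+\cdots$ be any formal power series over a real associative unital algebra such that $S(\tau)S(-\tau)=1$. Then
$$S^{[p]}(\tau):=\prod_{k=1}^{2N-1}\prod_{j=1}^{n_k}S(\gamma_{kj}\tau)=e^{\tau X}+O(\tau^{p+1}).$$
The number of factors is $(4N^2-1)/3\le p^6/3$. The list of coefficients is palindromic, and $|\gamma_{kj}|\le1$.

Taking $S(\tau)=e^{\tau A/2}e^{\tau B}e^{\tau A/2}$ gives $m(p)\le p^6$, which completes Theorem 2.

For the rest of this section we work modulo $\tau^{p+1}$ and write $S(\tau)=\sum_iS_i\tau^i$.

**Lemma 7.** There is a unique series
$$h(\theta,\beta)=1+\sum_{d=1}^p\tau^dh_d(\theta,\beta),\qquad h_d=\sum_{n=1}^dc_{dn}(\beta)(\cos n\theta-1),$$
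with algebra-valued trigonometric polynomials $c_{dn}$, such that
$$h(\theta+\beta,\beta)=h(\theta-\beta,\beta)\,S\big(\tau\rho(\beta)\sin\beta\sin\theta\big).\tag{7}$$
Moreover, $\deg c_{dn}\le d(b+1)-n$, and $h$ is even and $\pi$-periodic in $\beta$.

*Proof.* Put $h_0=1$ and $u=\rho(\beta)\sin\beta\sin\theta$. Suppose that $h_1,\dots,h_{d-1}$ have been found, and let $\tilde h=\sum_{i<d}\tau^ih_i$. Then
$$\tilde h(\theta-\beta,\beta)S(\tau u)-\tilde h(\theta+\beta,\beta)\equiv\tau^dr(\theta,\beta)\pmod{\tau^{d+1}},\tag{8}$$
where
$$r=\sum_{i=1}^dh_{d-i}(\theta-\beta,\beta)\,u^iS_i.$$
By induction, $r$ has degree at most $d$ in $\theta$ and at most $d(b+1)$ in $\beta$. It is divisible by $\rho(\beta)\sin\beta$.

Replace $\theta$ by $-\theta$ in (8), and multiply on the right by $S(\tau u)$. Since $\tilde h$ is even in its first argument and $S(-\tau u)S(\tau u)=1$, the left side becomes the negative of the left side of (8). Hence $r$ is odd in $\theta$:
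$$r=\sum_{n=1}^dr_n(\beta)\sin n\theta.$$

In degree $d$, equation (7) reads $h_d(\theta+\beta,\beta)-h_d(\theta-\beta,\beta)=r$. Because
$$\cos n(\theta+\beta)-\cos n(\theta-\beta)=-2\sin n\theta\sin n\beta,$$
its unique solution of the stated form is
$$c_{dn}=-\frac{r_n}{2\sin n\beta}.$$
By the divisibility property of $\rho$, this is a trigonometric polynomial. Its degree is at most $d(b+1)-n$. This completes the induction.

Finally, substitute $(\theta,-\beta)$ and $(\theta+\pi,\beta+\pi)$ for $(\theta,\beta)$ in (7). This shows that $h(\theta,-\beta)$ and $h(\theta,\beta+\pi)$ also solve (7). By uniqueness, both equal $h$. $\square$

**Proof of Theorem 6.** By Lemma 7 we can write $h(\pi,\beta)=F(\sin^2\beta)$, where
$$F(z)=1+\sum_{d=1}^p\tau^dF_d(z),\qquad\deg F_d\le d(b+1)/2.$$
Series obeying these degree bounds form a group under multiplication. The product in Lemma 5 is therefore a polynomial in $z$ of degree at most $p(b+1)/2<N$. By that lemma it is constant. At $z=1$ we obtain
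$$h(\pi,0)=\prod_{k=1}^{2N-1}h(\pi,\beta_k)^{(-1)^{k-1}}.\tag{9}$$

To evaluate the left side, differentiate (7) in $\beta$ at $\beta=0$. This gives
$$2\,\partial_\theta h(\theta,0)=h(\theta,0)\,\tau X\sin\theta.$$
Since $h(0,0)=1$, it follows that $h(\pi,0)=e^{\tau X}$.

For the right side, recall that $N$ is a power of two and $k<2N$. Hence $2n_k\beta_k=\pi k/\gcd(k,N)$ is an odd multiple of $\pi$. Start from $h(0,\beta_k)=1$ and apply (7) at $\theta=(2j-1)\beta_k$ for $j=1,\dots,n_k$. This gives
$$h(\pi,\beta_k)=\prod_{j=1}^{n_k}S\big(\tau\rho(\beta_k)\sin\beta_k\sin((2j-1)\beta_k)\big).$$
These coefficients are invariant under $j\mapsto n_k+1-j$, so negating them inverts the product. Thus (9) is the asserted identity. Blocks $k$ and $2N-k$ coincide, so the whole list is palindromic.

For $0\le v\le\log_2N$, exactly $N/2^v$ indices $k$ have 2-adic valuation $v$, and each has $n_k=N/2^v$. Hence $\sum_kn_k=(4N^2-1)/3$. For $p\ge4$ we have $N\le p(b+1)\le p^3/2$. For $p=2,3$ we have $N=4,8$ respectively, so again $N\le p^3/2$. $\square$

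## 5. The upper bound in Theorem 1

In this section assume that $\sum_a\|H_a\|\le1$, and put $X=i\sum_aH_a$. Let
$$S(\tau)=e^{i\tau H_1/2}\cdots e^{i\tau H_J/2}\,e^{i\tau H_J/2}\cdots e^{i\tau H_1/2}$$
be the Strang step. The implied constants in the next proposition and its proof are absolute.

**Proposition 8.** Put $c_0=2\int_{\mathbb R}e^{-\cosh x}dx$. For every sufficiently large integer $q$, with $T=c_0q$, there is a product of $O(q^2\log^{14}q)$ Strang steps that is within $O(q^32^{-q})$ of $e^{TX}$. Its coefficients are real and independent of the $H_a$. For each generator, their partial sums lie in $[-T,2T]$.

*Proof.* Put $\kappa=q^{-3}$.

**Step 1: an accurate basic step.** Let $p=\lceil\log q\rceil$ and $\nu=p^6$, and define
$$\Psi(\tau)=S^{[p]}(\tau/\nu)^\nu.$$
This is an entire function, consisting of at most $p^{12}$ Strang steps. It is unitary for real $\tau$, and it satisfies $\Psi(\tau)\Psi(-\tau)=1$ and $\Psi'(0)=X$.

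Since $\sum|\gamma_{kj}|\le\nu$, the $n$th Taylor coefficient of $S^{[p]}(\tau/\nu)$ has norm at most $1/n!$. Theorem 6 therefore gives
$$\|S^{[p]}(\tau/\nu)-e^{\tau X/\nu}\|\le\frac4{(p+1)!}\qquad(\tau\in\mathbb C,\ |\tau|\le1).$$
Taking $\nu$th powers, we obtain for large $q$
$$\|\Psi(\tau)-e^{\tau X}\|\le e\big(e^{4\nu/(p+1)!}-1\big)\le\kappa\qquad(|\tau|\le1).\tag{10}$$

**Step 2: a slowly varying clock.** We use a doubly exponential profile, as in the quadrature rules of [12]. Define the entire functions
$$a(s)=e^{-\cosh(s/(2q))},\qquad\tau(s,\delta)=\int_{s-\delta/2}^{s+\delta/2}a(u)\,du,$$
$$P(s,\delta)=\Psi(\tau(s,\delta)),\qquad P_0(s,\delta)=e^{\tau(s,\delta)X}.$$
Note that $\int_{\mathbb R}a=T$.

For real $s_0$, put $w(s_0)=\exp\big(-e^{|s_0|/(2q)}/11\big)\le1$. We have $\operatorname{Re}\cosh(x+iy)=\cosh x\cos y$ and $\cos(1)/(2e)>1/11$. It follows that
$$|a(s)|\le w(s_0)\qquad(s\in\mathbb C,\ |s-s_0|\le2q).$$
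Thus $|\tau(s,\delta)|\le w(s_0)$ whenever $|s-s_0|\le q+1$ and $|\delta|\le1$. On that domain, (10) and the Schwarz lemma give
$$\|P-P_0\|\le\kappa w(s_0),\qquad\|P-1\|\le2,\qquad\|P_0-1\|\le2.\tag{11}$$

**Step 3: a modified generator.** We show that $P$ is very close to one step of a differential equation whose coefficients are polynomial in $\delta^2$. This is a form of backward error analysis [6, Chapter IX].

Let $\mathcal M$ be the algebra of polynomials in $\delta$ modulo $\delta^{q+1}$, with entire matrix-valued functions of $s$ as coefficients. It acts on itself by left multiplication. Let $D=\delta\partial_s$, so that $e^{xD}$ is the shift $s\mapsto s+x\delta$. The operator $D$ and the elements of $\delta\mathcal M$ raise the order in $\delta$, so all their exponential, logarithmic and BCH series terminate.

Given $Z\in\delta\mathcal M$, regard it as a polynomial in $\delta$ of degree at most $q$. Solve
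$$\partial_xV=V\,Z(s+x\delta,\delta),\qquad V(-\tfrac12)=1,$$
and put $\Phi_Z(s,\delta)=V(\tfrac12)$. This function is entire in $(s,\delta)$. As operators on $\mathcal M$,
$$e^{D+Z}=e^{D/2}\,\Phi_Z\,e^{D/2}.\tag{12}$$
Indeed, $K(x)=e^{D/2}V(x)e^{xD}$ satisfies $K(-\frac12)=1$ and $K'=K(D+Z)$.

Put $\mathcal T=e^{D/2}Pe^{D/2}$ and $\mathcal T_0=e^{D/2}P_0e^{D/2}$. For $g\in\mathcal M$, the commutator $[D,g]$ is multiplication by $\delta\partial_sg$. The BCH formula therefore shows that
$$\log\mathcal T=D+Z\quad\text{for some }Z\in\delta\mathcal M.$$
By (12), we have $\Phi_Z\equiv P\pmod{\delta^{q+1}}$ and $\log\mathcal T_0=D+\delta aX$.

The substitution $\delta\mapsto-\delta$ sends $D$ to $-D$ and $\mathcal T$ to $\mathcal T^{-1}$. Hence $Z$ is odd in $\delta$. Its linear term is $\delta aX$, since $\Psi'(0)=X$. We can thus write
$$Z=\delta\big(a(s)X+R(s,\delta)\big),$$
where $R$ is a polynomial in $\delta^2$ and $R(s,0)=0$.

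To bound $R$, fix a real $s_0$ and give $\mathcal M$ the norm
$$\Big\|\sum_{n=0}^qg_n\delta^n\Big\|_*=\sum_{n=0}^q10^{-n}\sup_{|s-s_0|\le q+1-n}\|g_n(s)\|.$$
This norm is submultiplicative. By Cauchy's estimate, $D$ has operator norm at most $1/10$. The three differences in (11) vanish at $\delta=0$, so Cauchy's estimates in $\delta$ give
$$\|P-P_0\|_*\le\kappa w(s_0)/9,\qquad\|P-1\|_*\le2/9,\qquad\|P_0-1\|_*\le2/9.$$
Consequently $\mathcal T-1$ and $\mathcal T_0-1$ have operator norm at most $\frac{11}9e^{1/10}-1<\frac12$. The logarithmic series then gives
$$\|\delta R\|_*\le\|\log\mathcal T-\log\mathcal T_0\|\le2\|\mathcal T-\mathcal T_0\|\le\kappa w(s_0)/4.$$
In particular,
$$\|R(s,\delta)\|\le3\kappa w(s_0)\qquad(|s-s_0|\le1,\ |\delta|\le1/10).\tag{13}$$

For real $s$ and complex $|\delta|\le1/10$, it follows that $\|\Phi_Z\|\le2$, and hence $\|\Phi_Z-P\|\le5$. This difference vanishes to order $q+1$ at $\delta=0$. By the Schwarz lemma,
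$$\|\Phi_Z(s,\delta)-P(s,\delta)\|\le50\,\delta\,2^{-q}\qquad(s\in\mathbb R,\ 0<\delta\le1/20).\tag{14}$$

**Step 4: an analytic family.** For real $s\le s'$ and complex $|\delta|<1/10$, let $U_\delta(s,s')$ solve
$$\partial_{s'}U_\delta=U_\delta\big(a(s')X+R(s',\delta)\big),\qquad U_\delta(s,s)=1.$$
We have $\int_{\mathbb R}w=O(q)$, so (13) gives $\int_{\mathbb R}\|R\|\,ds\le1/q$ for large $q$. Since $aX$ is anti-Hermitian on the real line,
$$\|U_\delta(s,s')^{\pm1}\|\le e^{1/q}.$$
The generator has norm at most $2w$, which is integrable. Therefore
$$F(\delta^2)=U_\delta(-\infty,\infty)$$
defines a holomorphic function $F(z)$ on $|z|<1/100$. It satisfies $F(0)=e^{TX}$ and $\|F^{\pm1}\|\le e^{1/q}$.

Put $L=2q\log(11q)+1$. For $0<\delta\le1/20$, define the product formula
$$Q(\delta)=\prod_{|j|\le L/\delta}P(j\delta,\delta).$$
Its factors are unitary, and $\Phi_Z(s,\delta)=U_\delta(s-\delta/2,s+\delta/2)$. Telescoping with (14) shows that $Q(\delta)$ is within $O(L2^{-q})$ of $U_\delta(-s_1,s_1)$, where $s_1=(\lfloor L/\delta\rfloor+\frac12)\delta\ge L-1$. The two tails contribute $O(e^{-q})$, because
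$$\int_{L-1}^\infty w(s)\,ds=2q\int_q^\infty\frac{e^{-y}}y\,dy\le2e^{-q}.$$
Since $Q^{-1}$ and $F^{-1}$ are bounded, we conclude that
$$\|Q(\delta)^{\pm1}-F(\delta^2)^{\pm1}\|=O(q^22^{-q}).\tag{15}$$

**Step 5: cancellation.** The function
$$G(z)=\prod_{k=1}^{2q-1}F\Big(z\sin^2\frac{k\pi}{2q}\Big)^{(-1)^{k-1}}$$
is holomorphic with norm at most $e^2$ on $|z|<1/100$. By Lemma 5, $G(z)=e^{TX}+O(z^q)$. The Schwarz lemma gives
$$\|G(1/400)-e^{TX}\|\le(e^2+1)4^{-q}.$$
Put $\delta_k=\frac1{20}\sin\frac{k\pi}{2q}$. By (15) and telescoping, the product formula
$$W=\prod_{k=1}^{2q-1}Q(\delta_k)^{(-1)^{k-1}}$$
is within $O(q^32^{-q})$ of $e^{TX}$. The number of factors $\Psi$ in $W$ is at most
$$\sum_k\Big(\frac{2L}{\delta_k}+1\Big)=O(Lq\log q)=O(q^2\log^2q).$$
Each of them consists of $O(\log^{12}q)$ Strang steps.

It remains to bound the partial sums. In each $Q(\delta_k)$, the times $\tau(j\delta_k,\delta_k)$ are positive and sum to $T-O(e^{-q})$. So between factors $\Psi$, all partial sums of $W$ lie in $[-1,T+1]$. Inside one factor $\Psi(\tau)$ they move by at most $2|\tau|\le1$, since $\sum|\gamma_{kj}|\le\nu$. They therefore lie in $[-T,2T]$ for large $q$. $\square$

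**Proof of Theorem 1(b).** Return to the normalization $\|H_a\|\le1$. Take $q=\lceil2\ell\rceil$, and divide $[0,t]$ into $\lceil Jt/T\rceil$ intervals of equal length $t_1\le T/J$. On each interval apply Proposition 8 to the terms $(t_1/T)H_a$.

The total error is $O(Jt\,q^32^{-q})$. This is at most $\varepsilon$ when $\varepsilon_0$ is small enough, because $t=\varepsilon e^\ell$ and $2\log2>1$. The resulting formula is confined, and its length is
$$O\big(J(Jt/q+1)\,q^2\log^{14}q\big)=O_J\big((t+\ell)\,\ell\log^{14}\ell\big).\qquad\square$$

## 6. What remains open

The constructions are asymptotic, and we have not optimized the constants or the exponent 14. Three gaps remain.

1. At fixed error, our bounds on $M$ are $\Omega(t)$ and $t(\log t)^{1+o(1)}$.
2. For $t\ll\log(1/\varepsilon)$, we prove the need for a nearly quadratic term in $\log(1/\varepsilon)$ only for confined formulas.
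3. Theorem 2 shows that $m(p)$ grows polynomially, but places the exponent only between 2 and 6.
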